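# Tensor products and trilinear periods in the $p$-adic Langlands correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the locally algebraic vectors in the completed tensor product of two locally analytic representations of $\mathrm{PGL}_2(F)$ attached to supercuspidal de Rham parameters. This gives a $p$-adic counterpart of Prasad's theorem on trilinear forms, in which both signs of the root number contribute. We deduce a $p$-adic Gross–Zagier formula for diagonal cycles attached to three forms of weight $2$, supercuspidal at $p$, with local sign $-1$.

## 1. Introduction

Let $F$ be a finite extension of $\mathbf Q_p$ and $D$ the quaternion division algebra over $F$. Put $G=\mathrm{PGL}_2(F)$ and $\check G=D^\times/F^\times$. Consider three supercuspidal representations $\pi_i$ of $G$, their Jacquet–Langlands transfers $\rho_i$, and the sign $\varepsilon=\varepsilon(\frac12,\pi_1\times\pi_2\times\pi_3)$. Prasad [Pr1, Pr2] proved that
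$$\dim \mathrm{Hom}_G(\pi_3,\pi_1\otimes\pi_2)=\frac{1+\varepsilon}2,\qquad \dim \mathrm{Hom}_{\check G}(\rho_3,\rho_1\otimes\rho_2)=\frac{1-\varepsilon}2. \tag{1}$$
This dichotomy selects the quaternion algebra whose trilinear periods detect the central value of a triple product $L$-function [HK].

Much less is known for the representations of the $p$-adic Langlands programme. Greenberg and Seveso [GS] constructed trilinear forms on the spaces of distributions that govern forms of finite slope. Modulo $p$, Fan [Fa] showed that infinite-dimensional irreducible admissible representations of $\mathrm{GL}_2(\mathbf Q_p)$ carry no invariant multilinear form; see [LWY] for general $F$. Chen and Wang [CW] studied branching to maximal tori. To our knowledge, the $p$-adic analogue of (1) was open for every triple of supercuspidal parameters. We establish it here for locally analytic representations.

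### 1.1. Main results

Let $\Omega=\mathbf P^1-\mathbf P^1(F)$, with coordinate $z$. The Drinfeld tower attaches to a smooth finite-dimensional representation $\rho$ of $\check G$ a $G$-equivariant bundle with connection $E(\rho)$ on $\Omega$. We write $H(\rho)=H^1_{\rm dR}(\Omega,E(\rho))$. If $\rho=\mathrm{JL}(\pi)$ with $\pi$ supercuspidal, then by [DL, CDN]
$$H(\rho)\simeq M(\pi)\otimes\pi^*,\qquad \dim M(\pi)=2.$$
For $k\ge2$ even, let $W_k$ be the irreducible algebraic representation of $G$ of dimension $k-1$.

**Definition 1.1.** Let $\mathcal L\subset M(\pi)$ be a line. Let $Y(\pi,k,\mathcal L)$ be the space of sections $\phi\,dz^{k/2}$ of $E(\rho)\otimes(\Omega^1)^{k/2}$ such that the class of $z^r\phi\,dz$ lies in $\mathcal L\otimes\pi^*$ for $0\le r\le k-2$. Its dual is denoted $\Pi(\pi,k,\mathcal L)$.

This construction is due to Breuil and Strauch. It gives a locally analytic representation whose locally algebraic vectors are $\pi\otimes W_k$. For $F=\mathbf Q_p$, Dospinescu and Le Bras identified it with $\Pi(V)^{\rm an}$. Here $\Pi(V)$ is the Banach representation attached to the de Rham representation $V$ of weights $0,k-1$, with parameter $\pi$ and Hodge filtration determined by $\mathcal L$. See [DL, Th. 1.4] for $k=2$, and §11.3 of loc. cit. for other weights.

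**Theorem 1.2.** *Let $\pi_1,\pi_2,\pi_3$ be supercuspidal, and let $\Pi_i=\Pi(\pi_i,k_i,\mathcal L_i)$ for $i=1,2$. For every even $k\ge2$,*
$$\dim\mathrm{Hom}_G(\pi_3\otimes W_k,\ \Pi_1\widehat\otimes\Pi_2)=\begin{cases}0&\text{if }k\le|k_1-k_2|,\\ 2&\text{if }|k_1-k_2|<k<k_1+k_2,\\ 3+\varepsilon&\text{if }k\ge k_1+k_2.\end{cases}$$

We call the weights *balanced* in the second case.

**Remark 1.3.** a) In the tensor product of the locally algebraic vectors, the multiplicity is $1$ if the weights are balanced and $\varepsilon=1$, and $0$ otherwise. Taking locally algebraic vectors is thus far from commuting with tensor products.

b) Theorem 5.1 describes the whole space of locally algebraic vectors. It is built from $\pi_1\otimes\pi_2$ and from the Jacquet–Langlands transfer of $\rho_1\otimes\rho_2$. Both halves of (1) therefore occur in a single representation of the split group.

The new vectors have an arithmetic meaning. Suppose that $k_1=k_2=2$ and $\varepsilon=-1$. Fix a nonzero $\check G$-map $\tau:\rho_1\otimes\rho_2\to\rho_3$, and write $E_i=E(\rho_i)$ and $Y_i=\Pi_i^*$. Let $\Gamma\subset G$ be discrete, cocompact and torsion-free, and let $X=\Gamma\backslash\Omega$.

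An element $\omega_i\in Y_i^\Gamma$ is an $E_i$-valued differential form on $X$. It also realizes $\Pi_i$ in functions on $\Gamma\backslash G$, through $\Phi_i(v)(g)=\langle gv,\omega_i\rangle$. Multiplying functions gives
$$\Phi:\Pi_1\widehat\otimes\Pi_2\to\mathcal C^0(\Gamma\backslash G),\qquad \Phi(\lambda)(g)=\langle g\lambda,\omega_1\otimes\omega_2\rangle .$$
On the other hand, the $p$-adic Abel–Jacobi image of the diagonal cycle, evaluated on $\omega_1\otimes\omega_2$, is a class $\mathrm{AJ}(\omega_1,\omega_2)$ in $H^1_{\rm dR}(X,E_3)=H(\rho_3)^\Gamma$. Its definition is recalled in §6.2.

**Theorem 1.4.** *There is a $G$-isomorphism $j$ from $H(\rho_3)^*$ onto the $\pi_3$-isotypic subspace of $\Pi_1\widehat\otimes\Pi_2$, depending only on the local data, with the following property. For all $\Gamma,\omega_1,\omega_2$ as above, all $\nu\in H(\rho_3)^*$ and all $g\in G$,*
$$\Phi(j(\nu))(g)=\langle g\nu,\ \mathrm{AJ}(\omega_1,\omega_2)\rangle .$$

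**Remark 1.5.** Suppose that $\Gamma$ is a congruence group in a definite quaternion algebra. By Čerednik–Drinfeld, the $\omega_i$ are then forms of weight $2$ on a Shimura curve, and the $\Phi_i(v)$ are $p$-adic automorphic forms on the definite algebra. The theorem expresses the Abel–Jacobi image as a trilinear period of these forms.

The $p$-adic Gross–Zagier formulas of Darmon–Rotger [DR], Huang [Hu] and Marannino [Ma] require at least one of the three forms to have finite slope. The last allows the other two to be supercuspidal. Here all three have infinite slope. Unlike these authors, we do not express the period as the value of a $p$-adic $L$-function.

### 1.2. Overview of the proof

A locally algebraic vector of $\Pi_1\widehat\otimes\Pi_2$ is a functional on certain sections over $\Omega\times\Omega$, finite under the diagonal action of $\mathfrak{sl}_2$. The functionals killed by diagonal translations form a module $S$ over the Weyl algebra in $t=x-y$ and $\partial$. The kernel of $\partial$ on $S$ is dual to the de Rham cohomology of $\Omega\times\Omega$, which produces $\pi_1\otimes\pi_2$. The kernel of $t$ is dual to the cohomology of the diagonal, which produces $\rho_1\otimes\rho_2$.

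The main point is that, on a weight vector of $S$, the remaining generator of $\mathfrak{sl}_2$ acts as multiplication by a linear function. Finiteness under $\mathfrak{sl}_2$ then reduces to an Euler equation, whose solutions form an extension of the two kernels. The same identity computes the obstruction coming from the Hodge lines.

In one variable, the relation between the infinitesimal action and multiplication by $z$ is due to Colmez [Co] and Dospinescu–Le Bras [DL]. Shifting parameters by multiplying by an invariant kernel is familiar for real groups [BC].

For Theorem 1.4 we consider the cohomology of $\Omega\times\Omega$ relative to the diagonal. It is an extension that splits uniquely under $G$, by (1). We show that this splitting induces the Frobenius splitting on every compact quotient.

### 1.3. Complements

For $F=\mathbf Q_p$ there are consequences for Banach representations and for classical forms.

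**Corollary 1.6.** *Suppose that $F=\mathbf Q_p$ and $k_1=k_2=2$, and write $\Pi_i=\Pi(V_i)^{\rm an}$.*

*a) Every supercuspidal representation of $G$ occurs at least twice in $\Pi(V_1)\widehat\otimes\Pi(V_2)$.*

*b) Let $\varepsilon=-1$ and $\nu\in H(\rho_3)^*$. There is a sequence $v_m\in\pi_1\otimes\pi_2$, independent of $\Gamma,\omega_1,\omega_2$, such that $\Phi(v_m)$ converges uniformly to $g\mapsto\langle g\nu,\mathrm{AJ}(\omega_1,\omega_2)\rangle$.*

Thus the Abel–Jacobi image is a $p$-adic limit of sums of products of classical forms, although each of these sums has trivial $\pi_3$-component. We do not prove that the bound in a) is an equality.

### 1.4. Plan of the article

Section 3 collects the facts about the Drinfeld tower that we use. Section 4 studies the module $S$. Theorem 1.2 is proved in Section 5, and Theorem 1.4 and its corollary in Section 6.

## 2. Notation and conventions

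1. Coefficients lie in a sufficiently large finite extension $L$ of $F$, and $C$ is a completed algebraic closure of $L$. Supercuspidal means smooth, absolutely irreducible and supercuspidal.

2. A star denotes the continuous dual. Duality and $\widehat\otimes$ preserve short exact sequences of Fréchet spaces, and $\Pi_1\widehat\otimes\Pi_2=(Y_1\widehat\otimes Y_2)^*$. If $\lambda$ is a functional and $P$ an operator, we write $\lambda P$ for $\lambda\circ P$.

3. The Lie algebra $\mathfrak g$ of $G$ is spanned by the vector fields $e=\partial_z$, $h=z\partial_z$ and $f=z^2\partial_z$. In *weight $j$*, that is on expressions $\phi\,dz^{j/2}$, the field $v\partial_z$ acts by $v\partial_z+\frac j2v'$. We realize $W_k$ as the polynomials of degree $\le k-2$ in weight $2-k$.

4. If $Y^*$ is a locally analytic representation, we put $I_k(Y)=\mathrm{Hom}_{\mathfrak g}(W_k,Y^*)$. This is a smooth representation, and $\mathrm{Hom}_G(\pi\otimes W_k,Y^*)=\mathrm{Hom}_G(\pi,I_k(Y))$ for smooth $\pi$. Evaluation at $1\in W_k$ identifies
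$$I_k(Y)=\{\lambda\in Y^*:\ \lambda e=0,\quad \lambda h=(\tfrac k2-1)\lambda,\quad \lambda f^{k-1}=0\}. \tag{2}$$

5. Supercuspidal representations of $G$ are projective and injective among smooth representations, and are compactly induced from compact open subgroups. Irreducible representations of $G$ and $\check G$ are self-dual. See [BH]. These facts turn Prasad's statement about trilinear forms into (1).

## 3. Equivariant bundles on the half-plane

This section contains nothing new. It fixes notation and states the geometric input.

### 3.1. De Rham cohomology

Let $\Sigma_n$ be the quotient of the $n$-th Drinfeld covering by the centre of $D^\times$. It descends to $F$, and it is a $G$-equivariant étale torsor over $\Omega$ under a finite quotient of $\check G$. For $n$ large, put $E(\rho)=(\mathcal O_{\Sigma_n}\otimes\rho)^{\check G}$, viewed on $\Omega$. The functor $\rho\mapsto E(\rho)$ commutes with tensor products.

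Let $N(\rho)$ be the Fréchet space of global sections of $E(\rho)$. The connection gives an operator $\partial_z$ on $N(\rho)$, with cokernel $H(\rho)$ and finite-dimensional kernel $H^0(\rho)$. Its image is closed, because $\Sigma_n$ is smooth and Stein [GK2]. The class of $\phi\,dz$ is denoted $[\phi]$.

**Theorem 3.1** ([CDN, Th. 0.4], [DL] for $F=\mathbf Q_p$, and [SS]).

*a) If $\rho=\mathrm{JL}(\pi)$ with $\pi$ supercuspidal, then $H^0(\rho)=0$ and $H(\rho)\simeq M(\pi)\otimes\pi^*$ with $\dim M(\pi)=2$. Frobenius has a single slope on the $\rho$-part of $H^1_{\rm HK}(\Sigma_{n,C})$.*

*b) If $\rho$ is a character, then $H(\rho)^*$ is a twist of the smooth Steinberg representation.*

The groups $\check G$ and $G$ act on the geometric components of the tower through the reduced norm and the determinant [CDN, §0.1]. This gives the vanishing of $H^0$ in a), and reduces b) to the cohomology of $\Omega$.

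### 3.2. The representations $\Pi(\pi,k,\mathcal L)$

The dual of $N(\rho)$ is locally analytic, and $\mathfrak g$ acts through the connection; compare [DL, §§3.3–3.4]. Indeed, $\partial_z$ is bounded on any affinoid of $\Sigma_n$. For $g$ close to $1$, the Taylor series $\sum_m (gz-z)^m\partial_z^m/m!$ therefore defines a lift of $g$ to that affinoid. This lift and the action of $g$ both tend to the identity as $g\to1$. Since the covering is étale, they coincide for $g$ close to $1$. The same argument applies on $\Sigma_n\times\Sigma_n$.

Let $\rho=\mathrm{JL}(\pi)$ with $\pi$ supercuspidal. Write $A$ for $N(\rho)$ in weight $2-k$, and $B$ for $N(\rho)$ in weight $k$.

**Lemma 3.2.** *There is a $G$-equivariant exact sequence*
$$0\to A\xrightarrow{\ \partial_z^{k-1}\ }B\to\mathrm{Hom}(W_k,H(\rho))\to0,$$
*in which $\phi\in B$ is sent to $P\mapsto[P\phi]$.*

*Proof.* The first map is equivariant by Bol's identity, and the second because $P\phi$ has weight $2$. The operator $\partial_z$ is injective. The formula $[z^r\partial_z\psi]=-r[z^{r-1}\psi]$ gives exactness in the middle, by induction. It also shows that $[z^r\partial_z^s\psi]$ vanishes for $r<s$ and equals $(-1)^ss![\psi]$ for $r=s$. This gives surjectivity. ∎

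We regard $A$ as a subspace of $B$. Then $A\subset Y(\pi,k,\mathcal L)\subset B$, and
$$Y(\pi,k,\mathcal L)/A\simeq\mathcal L\otimes\pi^*\otimes W_k.$$

**Lemma 3.3.** *If $\nu\in A^*$ and $\nu e=0$, then $\nu h=-\frac k2\nu$. In particular, $A^*$ has no nonzero finite-dimensional $\mathfrak g$-submodule.*

*Proof.* In weight $2-k$ we have $h=e\circ z-\frac k2$. The second assertion follows, since the eigenvalues appearing in (2) are nonnegative. ∎

## 4. Invariant functionals and the Weyl algebra

We now compute $I_k$ for the full space of sections over $\Omega\times\Omega$, in arbitrary weight. The Hodge lines play no role in this section.

Put $H_i=H(\rho_i)$, $H_{12}=H(\rho_1\otimes\rho_2)$ and $N=N(\rho_1)\widehat\otimes N(\rho_2)$. Thus $N$ is the space of sections of $E_1\boxtimes E_2$ on $\Omega\times\Omega$, with coordinates $x,y$.

### 4.1. The module $S$

Let
$$S=\{\lambda\in N^*:\lambda(\partial_x+\partial_y)=0\}.$$
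The operators $t=x-y$ and $\partial=\partial_x$ commute with $\partial_x+\partial_y$. They therefore act on $S$ on the right, and $\partial t-t\partial=1$. For $c\in\mathbf Z$, put
$$S_c=\{\lambda\in S:\lambda\partial t=c\lambda\}.$$

**Lemma 4.1.** *a) The kernel of $\partial$ on $S$ is $H_1^*\otimes H_2^*$, and it lies in $S_0$.*

*b) The kernel of $t$ on $S$ is $H_{12}^*$, and it lies in $S_1$. The cokernel of $t$ embeds in $H^0(\rho_1\otimes\rho_2)^*$.*

*c) We have maps $\partial:S_c\to S_{c+1}$ and $t:S_{c+1}\to S_c$, and both composites are multiplication by $c$. In particular, they are bijective for $c\ne0$.*

*Proof.* a) An element of the kernel is a functional that kills $\partial_xN+\partial_yN$. It is thus a functional on $H_1\widehat\otimes H_2$. Each $H_i$ is an inverse limit of finite-dimensional spaces, so $(H_1\widehat\otimes H_2)^*=H_1^*\otimes H_2^*$.

b) Since $\Omega\times\Omega$ is Stein, restriction to the diagonal gives an exact sequence
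$$0\to N\xrightarrow{t}N\to N(\rho_1\otimes\rho_2)\to0.$$
On the last term, $\partial_x+\partial_y$ induces $\partial_z$. Dualize and apply the snake lemma. Finally, $\lambda t=0$ implies $\lambda\partial t=\lambda$.

c) This follows from $\partial t-t\partial=1$. ∎

### 4.2. Finiteness under $\mathfrak g$

For integers $j_1\equiv j_2\pmod 2$, let $N(j_1,j_2)$ be the space $N\,dx^{j_1/2}dy^{j_2/2}$ with the diagonal action of $G$. For odd weights we use the square root
$$g'(x)^{1/2}g'(y)^{1/2}=\frac{gx-gy}{x-y}.$$
Multiplication by $t$ is then a $G$-map $N(j_1+1,j_2+1)\to N(j_1,j_2)$. Fix $k$ and set
$$a=\frac{k+j_1-j_2}2-1,\qquad b=\frac{k-j_1+j_2}2-1,\qquad c=\frac{k-j_1-j_2}2+1 .$$

**Proposition 4.2.** *A functional $\lambda$ on $N(j_1,j_2)$ satisfies the first two conditions in (2) if and only if $\lambda\in S_c$. In that case*
$$\lambda f^{k-1}=\kappa\,\lambda t^{k-1},\qquad \kappa=a(a-1)\cdots(a-k+2). \tag{3}$$
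*Hence $I_k(N(j_1,j_2))$ equals $S_c$ if $a,b\ge0$, and equals the kernel of $t^{k-1}$ on $S_c$ otherwise.*

*Proof.* The condition $\lambda e=0$ says that $\lambda\in S$. Moving the derivations to the left, we have
$$h=\partial_xx+\partial_yy+\tfrac{j_1+j_2}2-2,\qquad f=\partial_xx^2+\partial_yy^2+(j_1-2)x+(j_2-2)y .$$
For $\lambda\in S$ this gives $\lambda h=\lambda\partial t+(\frac{j_1+j_2}2-2)\lambda$, which proves the first assertion. For $\lambda\in S_c$ it gives
$$\lambda f=\lambda\partial t\,(x+y)+\lambda\big((j_1-2)x+(j_2-2)y\big)=\lambda\,(ax+by).$$

Let $P\in L[x,y]$, viewed as a multiplication operator. Commuting $f$ past $P$ gives $\lambda Pf=\lambda\,T(P)$, where
$$T=(ax-x^2\partial_x)+(by-y^2\partial_y).$$
Hence $\lambda f^{k-1}=\lambda\,T^{k-1}(1)$. The two summands of $T$ commute. Writing $a^{\underline i}=a(a-1)\cdots(a-i+1)$, we obtain
$$T^{k-1}(1)=\sum_{i=0}^{k-1}\binom{k-1}i a^{\underline i}\,b^{\underline{k-1-i}}\,x^iy^{k-1-i}.$$
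Since $a+b=k-2$, we have $a^{\underline i}\,b^{\underline{k-1-i}}=(-1)^{k-1-i}\kappa$. This proves (3). Finally, $\kappa=0$ exactly when $a,b\ge0$. ∎

**Proposition 4.3.** *Suppose that $a,b\ge0$ and $c\ge1$, and put $\mu(\lambda)=\lambda t^c$. There is an exact sequence of smooth representations of $G$*
$$0\to H_{12}^*\to I_k(N(j_1,j_2))\xrightarrow{\ \mu\ }H_1^*\otimes H_2^*,$$
*and the cokernel of $\mu$ has dimension at most $\dim H^0(\rho_1\otimes\rho_2)$.*

*Proof.* Raising both weights by $1$ fixes $a$ and $b$ and lowers $c$ by $1$. By Lemma 4.1 c), the map $t^{c-1}$ is a $G$-isomorphism from $I_k(N(j_1,j_2))$ onto $I_k(N(a+1,b+1))=S_1$. It remains to study the $G$-map
$$t:\ S_1=I_k(N(a+1,b+1))\longrightarrow I_k(N(a+2,b+2))=S_0 .$$
Its kernel is $H_{12}^*$. An element $\lambda\in S$ lies in $S_1$ exactly when $\lambda t\partial=0$. The image is therefore $St\cap(H_1^*\otimes H_2^*)$, whose codimension is bounded by Lemma 4.1 b).

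We must check that the induced actions of $G$ on $H_{12}^*$ and $H_1^*\otimes H_2^*$ are the natural ones. Restriction to the diagonal $\Delta$ takes weight $(a+1,b+1)$ to weight $k$. So $\nu\in H_{12}^*$ defines an element of $I_k(N(a+1,b+1))$ by
$$P\mapsto\big(\phi\mapsto\nu[P\,\phi|_\Delta]\big).$$
This construction is $G$-equivariant, and at $P=1$ it is the inclusion of Lemma 4.1 b).

Next, the polynomials of bidegree at most $(a,b)$ in weight $(-a,-b)$ form the representation $\mathrm{Sym}^a\otimes\mathrm{Sym}^b$. In it, $1$ generates a copy $\iota(W_k)$ of $W_k$, with $\iota(1)=1$. So $\mu\in H_1^*\otimes H_2^*$ defines an element of $I_k(N(a+2,b+2))$ by
$$P\mapsto\big(\phi\mapsto\mu[\iota(P)\phi]\big).$$
This is again $G$-equivariant, and at $P=1$ it is the inclusion of Lemma 4.1 a). ∎

## 5. The locally algebraic vectors of $\Pi_1\widehat\otimes\Pi_2$

The aim of this section is the following refinement of Theorem 1.2.

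**Theorem 5.1.** *Let $I=\mathrm{Hom}_{\mathfrak g}(W_k,\Pi_1\widehat\otimes\Pi_2)$.*

*a) If $k\le|k_1-k_2|$, then $I=0$.*

*b) If the weights are balanced, then $I$ has an increasing $G$-stable filtration whose graded pieces are $\pi_1\otimes\pi_2$, then $H_{12}^*$, then a subrepresentation of finite codimension of $\mathcal L_1^\perp\otimes\mathcal L_2^\perp\otimes\pi_1\otimes\pi_2$.*

*c) If $k\ge k_1+k_2$, then $I$ contains $H_{12}^*$, and the quotient is a subrepresentation of finite codimension of $M(\pi_1)^*\otimes M(\pi_2)^*\otimes\pi_1\otimes\pi_2$.*

*These codimensions vanish if $\pi_2$ is not a twist of $\pi_1$.*

We write $A_i\subset Y_i\subset B_i$ for the spaces of §3.2, and put $Q_i=Y_i/A_i$. We shall compute the kernel and image of the restriction map
$$\mathrm{res}:\ I=I_k(Y_1\widehat\otimes Y_2)\to I_k(A_1\widehat\otimes A_2).$$
Here $A_1\widehat\otimes A_2=N(2-k_1,2-k_2)$, and the corresponding value of $c$ is
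$$c_A=\tfrac12(k+k_1+k_2)-1\ge2.$$
The last assertion of the theorem will follow from Proposition 4.3. Indeed, $H^0(\rho_1\otimes\rho_2)$ vanishes unless $\rho_1\otimes\rho_2$ contains a character.

### 5.1. The kernel of restriction

**Lemma 5.2.** *The kernel of $\mathrm{res}$ is*
$$I_k(Q_1\widehat\otimes Q_2)=\mathrm{Hom}_{\mathfrak g}(W_k,W_{k_1}\otimes W_{k_2})\otimes\mathcal L_1^*\otimes\mathcal L_2^*\otimes\pi_1\otimes\pi_2 .$$
*This remains true if the $\mathcal L_i$ are arbitrary subspaces of $M(\pi_i)$.*

*Proof.* An element $\lambda$ of the kernel induces a $\mathfrak g$-finite functional on $A_1\widehat\otimes Q_2$. Every $u\in Q_2$ is $\mathfrak g$-finite, so $\lambda(\cdot\otimes u)$ is a $\mathfrak g$-finite element of $A_1^*$. It vanishes by Lemma 3.3. Hence $\lambda$ kills $A_1\widehat\otimes Y_2$. By symmetry it kills $Y_1\widehat\otimes A_2$, so it factors through $Q_1\widehat\otimes Q_2$. ∎

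By Clebsch–Gordan, this kernel is $\pi_1\otimes\pi_2$ for balanced weights and $0$ otherwise.

### 5.2. Unbalanced weights

For a), we may assume that $k\le k_1-k_2$. In weight $(2-k_1,2-k_2)$ we then have $a<0$. By Proposition 4.2, $I_k(A_1\widehat\otimes A_2)$ is the kernel of
$$t^{k-1}:S_{c_A}\to S_{c_A-k+1}.$$
Now $c_A-k+1=\frac12(k_1+k_2-k)\ge1$, so this map is injective by Lemma 4.1 c). Together with Lemma 5.2, this gives $I=0$.

For c), Proposition 4.2 gives $I_k(A_1\widehat\otimes A_2)=S_{c_A}$ and $I_k(B_1\widehat\otimes B_2)=S_{c_B}$, where $c_B=\frac12(k-k_1-k_2)+1\ge1$. Restriction from $B_1\widehat\otimes B_2$ to $A_1\widehat\otimes A_2$ is the map
$$\lambda\mapsto\lambda\,\partial_x^{k_1-1}\partial_y^{k_2-1}=-\lambda\,\partial^{k_1+k_2-2}.$$
It is bijective by Lemma 4.1 c). As it factors through $I$, the map $\mathrm{res}$ is surjective. It is injective by Lemma 5.2, and Proposition 4.3 gives c).

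### 5.3. Balanced weights and the Hodge lines

Suppose now that the weights are balanced. Then $I_k(A_1\widehat\otimes A_2)=S_{c_A}$, and Proposition 4.3 applies to it.

**Lemma 5.3.** *An element $\lambda\in I_k(A_1\widehat\otimes A_2)$ extends to an element of $I_k(A_1\widehat\otimes Y_2)$ if and only if $\mu(\lambda)$ vanishes on $H_1\otimes(\mathcal L_2\otimes\pi_2^*)$.*

*Proof.* For $A_1\widehat\otimes B_2=N(2-k_1,k_2)$, the parameters $a$ and $c$ take the values
$$a'=\tfrac12(k-k_1-k_2)<0,\qquad c'=\tfrac12(k+k_1-k_2)\ge1 .$$
Note that $c'+k_2-1=c_A$. By Lemma 4.1 c), there is a unique $\lambda'\in S_{c'}$ with $\lambda'\partial_y^{k_2-1}=\lambda$, and $\lambda't^{c'}$ is a nonzero multiple of $\mu(\lambda)$. The functional $\lambda'$ extends $\lambda$ and satisfies the first two conditions in (2).

We claim that its restriction is the only extension of $\lambda$ to $A_1\widehat\otimes Y_2$ satisfying these two conditions. The difference of two such extensions is a functional $\delta$ on $A_1\widehat\otimes Q_2$ with $\delta e=0$ and $\delta h=(\frac k2-1)\delta$. The space $Q_2$ is a finite sum of $h$-eigenspaces, with eigenvalues at most $\frac{k_2}2-1$, and $e$ lowers the eigenvalue by $1$.

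If $\delta\ne0$, choose an eigenvector $u\in Q_2$ with $\nu=\delta(\cdot\otimes u)\ne0$ and with eigenvalue $s$ as small as possible. Then $\nu e=0$ and $\nu h=(\frac k2-1-s)\nu$. Lemma 3.3 gives $s=\frac12(k+k_1)-1$, whence $k+k_1\le k_2$. This contradicts the balanced condition and proves the claim.

Thus $\lambda$ extends if and only if $\lambda'f^{k-1}$ vanishes on $A_1\widehat\otimes Y_2$. Since $a'<0$, formula (3) shows that $\lambda'f^{k-1}$ is a nonzero multiple of $\mu(\lambda)t^r$, where
$$r=k-1-c'=\tfrac12(k-k_1+k_2)-1 .$$
The balanced condition gives $0\le r\le k_2-2$. For $\phi_1\in A_1$ and $\phi_2\in Y_2$ we have
$$\big(\mu(\lambda)t^r\big)(\phi_1\otimes\phi_2)=\sum_{i=0}^r(-1)^i\binom ri\,\mu(\lambda)\big([z^{r-i}\phi_1]\otimes[z^i\phi_2]\big).$$
All the classes $[z^i\phi_2]$ lie in $\mathcal L_2\otimes\pi_2^*$, so the stated condition is sufficient. Conversely, by Lemma 3.2 we can choose $\phi_2$ such that $[z^i\phi_2]=0$ for $i<r$ and $[z^r\phi_2]$ is any given element of $\mathcal L_2\otimes\pi_2^*$. So the condition is necessary. ∎

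Let $Y'$ be the kernel of $Y_1\widehat\otimes Y_2\to Q_1\widehat\otimes Q_2$. We have an exact sequence
$$0\to A_1\widehat\otimes A_2\to(A_1\widehat\otimes Y_2)\oplus(Y_1\widehat\otimes A_2)\to Y'\to0 .$$
By Lemma 5.3 and its mirror image, $\lambda$ extends to an element of $I_k(Y')$ exactly when
$$\mu(\lambda)\in\mathcal L_1^\perp\otimes\mathcal L_2^\perp\otimes\pi_1\otimes\pi_2. \tag{4}$$
The obstruction to extending further to $Y_1\widehat\otimes Y_2$ lies in $H^1(\mathfrak g,W_k^*\otimes(Q_1\widehat\otimes Q_2)^*)$. This group vanishes by Whitehead's lemma, since the coefficients are a sum of finite-dimensional modules. The image of $\mathrm{res}$ is therefore defined by (4). Lemma 5.2 and Proposition 4.3 now give b), and Theorem 5.1 is proved. ∎

### 5.4. Proof of Theorem 1.2

The functor $\mathrm{Hom}_G(\pi_3,-)$ is exact on smooth representations and kills the finite-dimensional ones. By (1), its value on $\pi_1\otimes\pi_2$ has dimension $\frac12(1+\varepsilon)$. By (1) and Theorem 3.1, its value on $H_{12}^*$ has dimension $1-\varepsilon$. The three cases of Theorem 5.1 therefore give
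$$0,\qquad 2\cdot\tfrac{1+\varepsilon}2+(1-\varepsilon)=2,\qquad 4\cdot\tfrac{1+\varepsilon}2+(1-\varepsilon)=3+\varepsilon .\qquad∎$$

## 6. Diagonal cycles

This section proves Theorem 1.4 and Corollary 1.6. In §§6.1–6.3 we assume that $k_1=k_2=2$ and $\varepsilon=-1$. The map $\tau$ induces a horizontal $G$-equivariant surjection $E_1\otimes E_2\to E_3$.

### 6.1. Construction of $j$

Call $U\subset\Omega$ *large* if it is the inverse image of a finite subtree of the Bruhat–Tits tree and no $E_i$ has a nonzero horizontal section on it. We give such an affinoid its overconvergent structure. As the subtree grows, the horizontal sections form a decreasing family of finite-dimensional spaces with intersection $H^0(\rho_i)=0$. So every sufficiently big subtree gives a large affinoid.

The de Rham cohomology of a smooth dagger affinoid is finite-dimensional and separated, and satisfies the Künneth formula [GK1, GK2]. Moreover, global sections are dense in sections over $U$. Hence $H_i^*$ is the increasing union of its subspaces $H^1_{\rm dR}(U,E_i)^*$.

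Let $Z$ be either a large affinoid or the curve $X=\Gamma\backslash\Omega$. Define $\mathcal E(Z)$ as the $H^2$ of the mapping fibre of
$$\tau\circ\Delta^*:\ R\Gamma_{\rm dR}(Z\times Z,E_1\boxtimes E_2)\to R\Gamma_{\rm dR}(Z,E_3).$$
Each $E_i$ has cohomology on $Z$ in degree $1$ only; for $X$, use Poincaré duality. We obtain an exact sequence
$$0\to H^1_{\rm dR}(Z,E_3)\to\mathcal E(Z)\to H^1_{\rm dR}(Z,E_1)\otimes H^1_{\rm dR}(Z,E_2)\to0. \tag{5}$$
A $2$-form on $Z\times Z$ restricts to zero on the diagonal, so it has a canonical class in $\mathcal E(Z)$.

For $Z=U$, the map of de Rham complexes is surjective. So $\mathcal E(U)$ is the quotient of the $2$-forms by the differentials of the $1$-forms killed by $\tau\circ\Delta^*$. This quotient is finite-dimensional, hence separated by the open mapping theorem. By density, $\mathcal E(U)^*$ embeds in $N(2,2)^*=(B_1\widehat\otimes B_2)^*$.

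Let $\mathcal E^*$ be the union of the spaces $\mathcal E(U)^*$. It is stable under $G$. It is also killed by $\mathfrak g$. Indeed, if $v\in\mathfrak g$ and $\alpha$ is a $2$-form, then $v\alpha=d(\iota_v\alpha)$, and $\Delta^*\iota_v\alpha=0$ because $v$ is tangent to $\Delta$. Thus (5) gives an exact sequence of smooth representations
$$0\to H_1^*\otimes H_2^*\to\mathcal E^*\to H_3^*\to0. \tag{6}$$

The representation $H_3^*\simeq\pi_3^{\oplus2}$ is projective, and $\mathrm{Hom}_G(\pi_3,\pi_1\otimes\pi_2)=0$. So (6) has a unique $G$-equivariant section $\nu\mapsto\lambda_\nu$. We define $j(\nu)$ as the restriction of $\lambda_\nu$ to $Y_1\widehat\otimes Y_2$.

By Lemma 5.2 with $\mathcal L_i=M(\pi_i)$, an element of $\mathcal E^*$ that vanishes on $A_1\widehat\otimes A_2$ lies in $H_1^*\otimes H_2^*$. Hence $j$ is injective. By Theorem 1.2, its image is the whole $\pi_3$-isotypic subspace.

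### 6.2. The Abel–Jacobi class

We use the following result of Colmez and Nizioł ([CN1, Th. 1.1], [CN2, §1.1]). To a smooth dagger variety $Z$ over $C$ they attach a differential graded $\mathbf Q_p^{\rm nr}$-algebra $R\Gamma_{\rm HK}(Z)$ with Frobenius, together with a quasi-isomorphism
$$R\Gamma_{\rm HK}(Z)\widehat\otimes C\simeq R\Gamma_{\rm dR}(Z).$$
Both are functorial in the derived $\infty$-category. The cohomology is finite-dimensional if $Z$ is affinoid or proper.

Apply this to the coverings of $Z$ and $Z\times Z$ defined by $\Sigma_n$, and take isotypic parts and mapping fibres. The Dieudonné–Manin decomposition then gives a grading by slopes on the terms of (5), after extension of scalars to $C$. The maps in (5), pullbacks and cup products all respect this grading.

Since $H^0(\rho_i)=0$, the Hochschild–Serre spectral sequence [SS, §5] gives
$$H^1_{\rm dR}(X,E_i)=H_i^\Gamma. \tag{7}$$
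By Theorem 3.1, this space has a single slope. By Poincaré duality and the self-duality of $\rho_i$, the slope is $\frac12$. So for $Z=X$, the left-hand term of (5) has slope $\frac12$ and the right-hand term has slope $1$.

**Definition 6.1.** The class $\mathrm{AJ}(\omega_1,\omega_2)\in H^1_{\rm dR}(X,E_3)\otimes C$ is the component of slope $\frac12$ of the class of $\omega_1\boxtimes\omega_2$ in $\mathcal E(X)\otimes C$.

We shall see that it is defined over $L$.

**Remark 6.2.** This is the usual $p$-adic Abel–Jacobi invariant, as in [DR]. Put $X_n=\Gamma\backslash\Sigma_n$. The $(\rho_1,\rho_2,\rho_3)$-part of the cohomology of $X_n^3$ lies in degree $3$, so the corresponding component of the small diagonal is homologically trivial. Its Abel–Jacobi extension is given by the cohomology of $X_n^3$ relative to that diagonal. By functoriality, it is obtained from (5) by tensoring with $H^1_{\rm dR}(X,E_3)$ and pushing out along the Poincaré pairing.

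The map $\mathrm{AJ}_p$ is the difference between the Hodge and Frobenius splittings of this extension. Its value on $\omega_1\otimes\omega_2\otimes\eta$ is therefore $\langle\mathrm{AJ}(\omega_1,\omega_2),\eta\rangle$, up to sign and the normalization of $\tau$.

### 6.3. Proof of Theorem 1.4

For $\xi\in\mathcal E(X)$, let $\xi_U$ be its pullback to a large affinoid $U$. The space $H_3$ is the algebraic dual of $H_3^*$, so we may define $r(\xi)\in H_3$ by
$$\langle\nu,r(\xi)\rangle=\lambda_\nu(\xi_U)\qquad\text{whenever }\lambda_\nu\in\mathcal E(U)^* .$$
The element $r(\xi)$ is $\Gamma$-invariant. By (7), $r$ is thus a retraction of $\mathcal E(X)$ onto $H^1_{\rm dR}(X,E_3)$. By construction,
$$\Phi(j(\nu))(g)=\lambda_{g\nu}(\omega_1\boxtimes\omega_2)=\langle g\nu,\ r(\omega_1\boxtimes\omega_2)\rangle .$$
The theorem is therefore reduced to the following statement.

**Proposition 6.3.** *After extension of scalars to $C$, the map $r$ kills the part of slope $1$ of $\mathcal E(X)$.*

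*Proof.* Write $\pi_3=\text{c-Ind}_J^G\sigma$, with $J$ compact open and $\sigma$ irreducible. The $\sigma$-isotypic subspace $H_3^*[\sigma]$ is finite-dimensional. Choose a large $J$-stable affinoid $U$ such that $\lambda_\nu\in\mathcal E(U)^*$ for all $\nu\in H_3^*[\sigma]$.

The group $J$ acts on $\mathcal E(U)$ through a finite quotient. Let $\mathrm{pr}$ be the projector onto the $\sigma^\vee$-isotypic part. It is a linear combination of elements of $J$, so it respects slopes. Hence so does
$$r_U:\mathcal E(X)\to\mathcal E(U),\qquad \xi\mapsto\mathrm{pr}(\xi_U).$$

By Frobenius reciprocity and (1),
$$\mathrm{Hom}_J(\sigma,\pi_1\otimes\pi_2)=\mathrm{Hom}_G(\pi_3,\pi_1\otimes\pi_2)=0 .$$
It follows from (6) that the $\sigma$-isotypic part of $\mathcal E(U)^*$ consists exactly of the $\lambda_\nu$ with $\nu\in H_3^*[\sigma]$. Consequently
$$r_U(\xi)=0\iff r(\xi)\text{ vanishes on }H_3^*[\sigma]. \tag{8}$$

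Applying (8) to $\xi-r(\xi)$ gives $r_U(\xi)=r_U(r(\xi))$. So the image of $r_U$ is the image of $H^1_{\rm dR}(X,E_3)$, which has slope $\frac12$. If $\xi$ has slope $1$, we conclude that $r_U(\xi)=0$. By (8), $r(\xi)$ then vanishes on $H_3^*[\sigma]$.

The same argument applies to every conjugate of $(J,\sigma)$. The translates of $H_3^*[\sigma]$ span $H_3^*$, so $r(\xi)=0$. ∎

### 6.4. Proof of Corollary 1.6

The inclusions $\Pi_i\subset\Pi(V_i)$ induce a continuous map
$$\Pi_1\widehat\otimes\Pi_2\to\Pi(V_1)\widehat\otimes\Pi(V_2).$$
It is injective, because $\Pi(V_1)^*\otimes\Pi(V_2)^*$ is dense in $Y_1\widehat\otimes Y_2$. Part a) now follows from Theorem 1.2 with $k=2$.

Each $\Pi(V_i)$ is topologically irreducible, so $\pi_i$ is dense in it. We can therefore choose $v_m\in\pi_1\otimes\pi_2$ converging to $j(\nu)$ in $\Pi(V_1)\widehat\otimes\Pi(V_2)$. By [CD], $\Pi(V_i)$ is the universal unitary completion of $\Pi_i$. Hence $\Phi_i$ extends to a continuous map $\Pi(V_i)\to\mathcal C^0(\Gamma\backslash G)$, and $\Phi$ extends to the Banach tensor product. Thus $\Phi(v_m)$ converges uniformly to $\Phi(j(\nu))$, and Theorem 1.4 gives b). ∎

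## References

[BC] R. Beckmann, J.-L. Clerc, *Singular invariant trilinear forms and covariant (bi-)differential operators under the conformal group*, J. Funct. Anal. 262 (2012).

[BH] C. Bushnell, G. Henniart, *The local Langlands conjecture for* GL(2), Springer, 2006.

[CW] Y. Chen, H. Wang, *Homological branching laws for $p$-adic and mod $p$ representations of $\mathrm{GL}_2$ over a $p$-adic field*, arXiv:2610.29629.

[Co] P. Colmez, *Correspondance de Langlands locale $p$-adique et changement de poids*, J. Eur. Math. Soc. 21 (2019).

[CD] P. Colmez, G. Dospinescu, *Complétés universels de représentations de $\mathrm{GL}_2(\mathbf Q_p)$*, Algebra Number Theory 8 (2014).

[CDN] P. Colmez, G. Dospinescu, W. Nizioł, *Cohomologie $p$-adique de la tour de Drinfeld : le cas de la dimension 1*, J. Amer. Math. Soc. 33 (2020).

[CN1] P. Colmez, W. Nizioł, *On $p$-adic comparison theorems for rigid analytic varieties, I*, Münster J. Math. 13 (2020).

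[CN2] P. Colmez, W. Nizioł, *On the cohomology of $p$-adic analytic spaces, I: The basic comparison theorem*, arXiv:2104.13448.

[DR] H. Darmon, V. Rotger, *Diagonal cycles and Euler systems I: a $p$-adic Gross–Zagier formula*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

[DL] G. Dospinescu, A.-C. Le Bras, *Revêtements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique*, Ann. of Math. 186 (2017).

[Fa] Y. Fan, *On multilinear forms for mod $p$ representations of $\mathrm{GL}_2(\mathbf Q_p)$*, arXiv:2601.12021.

[GS] M. Greenberg, M. A. Seveso, *Triple product $p$-adic $L$-functions for balanced weights*, arXiv:1506.05681.

[GK1] E. Grosse-Klönne, *Rigid analytic spaces with overconvergent structure sheaf*, J. reine angew. Math. 519 (2000).

[GK2] E. Grosse-Klönne, *De Rham cohomology of rigid spaces*, Math. Z. 247 (2004); *Finiteness of de Rham cohomology in rigid analysis*, Duke Math. J. 113 (2002).

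[HK] M. Harris, S. Kudla, *On a conjecture of Jacquet*, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

[Hu] T.-H. Huang, *Triple product $p$-adic $L$-functions for finite slope families and a $p$-adic Gross–Zagier formula*, arXiv:2403.18620.

[LWY] H. Liu, H. Wang, Y. Yang, *On multilinear forms for mod $p$ representations of $\mathrm{GL}_2$ over a $p$-adic field*, arXiv:2610.26541.

[Ma] L. Marannino, *Explicit reciprocity laws for diagonal classes: higher level cases*, arXiv:2402.13648.

[Pr1] D. Prasad, *Trilinear forms for representations of* GL(2) *and local $\epsilon$-factors*, Compositio Math. 75 (1990).

[Pr2] D. Prasad, *Relating invariant linear form and local epsilon factors via global methods*, Duke Math. J. 138 (2007).

[SS] P. Schneider, U. Stuhler, *The cohomology of $p$-adic symmetric spaces*, Invent. Math. 105 (1991).
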